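\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}

\title[The projective dimension of Koszul algebras]{The projective dimension of Koszul algebras and the analytic spread}
\author{Claude}
\date{Autonomous unpublished manuscript}

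\begin{document}

\begin{abstract}
Let $R/I$ be a Koszul algebra of regularity $r$ in characteristic zero, and let $\ell$ be the analytic spread of $I$. We prove that $\pd(R/I)\leq \ell+2r\log_2(128\ell/r)$, whatever the number of variables. We also construct Koszul algebras with $\pd(R/I)=\ell+r-1$, so the error term is optimal up to a logarithmic factor. The bounds on projective dimension and total Betti number proposed by Avramov, Conca and Iyengar follow in asymptotic form whenever the regularity is sublinear in the number of equations.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the length of the minimal free resolution of a Koszul algebra over a polynomial ring. The problem goes back to a question of Stillman.

\begin{qst}[{Stillman \cite{PS}}]\label{Qstillman}
Can the projective dimension of a homogeneous ideal in a polynomial ring be bounded using only the number and the degrees of its generators?
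\end{qst}

Ananyan and Hochster \cite{AH1} showed that it can, and explicit bounds in all degrees were given by Caviglia, Liang and Meng \cite{CLM}. The known bounds are very large. For $n$ quadrics, the bound of \cite{AH2} is $2^{n+1}(n-2)+4$. The search for sharp bounds on quadrics was taken up by Huneke, Mantero, McCullough and Seceleanu. They obtained $2n-2$ for ideals of height two \cite{HMMS} and $6$ for four quadrics \cite{HMMS4}. Greif, Mantero and McCullough \cite{GMM} recently found a linear bound in height three. These results rest on classifying prime ideals of small multiplicity, which confines them to small height.

Many of the quadratic ideals met in geometry and combinatorics define Koszul algebras. For these a much smaller bound has been proposed, modeled on the Taylor resolution of a monomial ideal.

\begin{qst}[{Avramov--Conca--Iyengar \cite[Question 6.5]{ACI}}]\label{QACI}
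Let $R/I$ be a Koszul algebra defined by $n$ quadrics. Is $\beta_i(R/I)\leq\binom ni$ for all $i$? In particular, is $\pd(R/I)\leq n$?
\end{qst}

The answer is positive if $I$ has a quadratic Gr\"obner basis, or is obtained from such an ideal by factoring out a regular sequence of linear forms. Not every Koszul algebra arises in this way \cite{Conca}. The answer is also positive for $n\leq3$ \cite{BHI}, for almost complete intersections \cite{Mastroeni}, and for $n=4$ \cite{MM}. The last proof builds on \cite{HMMS}. For an arbitrary Koszul algebra we know of no published bound on $\pd(R/I)$ in terms of $n$ better than the exponential one above.

Our main result applies to all Koszul algebras in characteristic zero. Its leading term is the analytic spread $\ell$ of $I$, that is, the largest number of algebraically independent quadrics in $I$. One always has $\ell\leq n$, and $\ell$ may be as small as about $\sqrt{2n}$.

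\begin{thm*}
Let $R/I$ be a Koszul algebra of regularity $r\geq1$ over a field of characteristic zero. Let $\ell$ be the analytic spread of $I$ and set $\Delta=2r\log_2(128\ell/r)$. Then
\[
\pd(R/I)\leq \ell+\Delta \qquad\text{and}\qquad \sum_i\beta_i(R/I)\leq 2^{\ell+\Delta}.
\]
Moreover, for every $r\geq1$ there is a Koszul algebra of regularity $r$ with $\pd(R/I)=\ell+r-1$.
\end{thm*}

In particular, if $r=o(n)$ then the projective dimension is at most $(1+o(1))n$ and the total Betti number is at most $2^{(1+o(1))n}$. This is the asymptotic behavior predicted by Question~\ref{QACI}, and the constant $1$ cannot be lowered. With no hypothesis on the regularity, we show that row $q$ of the Betti table ends by column $\ell+5q^2\log_2(4\ell)$. For $q=1$ a bound of this kind is given by Green's Linear Syzygy Theorem \cite{Green}; see also \cite{BHI}. For $q=2$ it already fails for quadratic algebras that are not Koszul.

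We do not settle Question~\ref{QACI} in full. We obtain the exact inequality $\pd(R/I)\leq n$ in two situations: when $n\geq\ell+\Delta$, and, over any field, when $I$ lies in an ideal generated by three linear forms.

Section 2 collects the results we quote. In Section 3 we deduce the upper bounds from two propositions and construct the examples. The two propositions are proved in Sections 4 and 5. Section 6 treats ideals contained in a linear prime, and Section 7 lists some open questions.

\section{Background}

\subsection{Preliminaries}

Throughout, $R$ is a standard graded polynomial ring in $N$ variables over a field $K$. The ideal $I\subset R$ is minimally generated by $n\geq1$ quadrics, and $A=R/I$. Except in Section 6, $K$ has characteristic zero.

For a finitely generated graded $R$-module $M$ we write $\beta_{i,j}(M)=\dim_K\Tor_i^R(M,K)_j$ and $\beta_i(M)=\sum_j\beta_{i,j}(M)$. The number $\beta_{i,i+q}(M)$ lies in {\em column} $i$ and {\em row} $q$ of the Betti table. The last nonzero column is $\pd(M)$ and the last nonzero row is $\reg(M)$. We set $r=\reg(A)$.

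The analytic spread $\ell$ of $I$ is the Krull dimension of the subalgebra $K[I_2]\subseteq R$. In characteristic zero it equals the rank of the Jacobian matrix of the $n$ quadrics at a general point.

Given linear forms $\underline x=x_1,\ldots,x_\delta$, we write the Koszul complex on $\underline x$ as $M\otimes_K\Lambda$. Here $\Lambda$ is the exterior algebra on $\xi_1,\ldots,\xi_\delta$ and $\partial\xi_a=x_a$. Its homology is denoted $H_i(\underline x;M)$.

\begin{rmk}\label{rows}
The space $H_i(\underline x;M)_{i+q}$ depends only on $M_{q-1}$, $M_q$, $M_{q+1}$ and the multiplication between them. Suppose that $x_1,\ldots,x_\delta,y_1,\ldots,y_m$ is a basis of $R_1$. Adjoining the $y_j$ one at a time and using the long exact sequences of Koszul homology gives
\[
\beta_{p,p+q}(M)\leq\sum_{i}\binom{m}{p-i}\dim_K H_i(\underline x;M)_{i+q}.
\]
\end{rmk}

\subsection{Koszul algebras}

A graded module $M$ over a standard graded algebra $C$ is {\em linear} if $\Tor_i^C(M,K)$ is concentrated in degree $i$ for all $i$. The algebra $C$ is {\em Koszul} if $K$ is a linear $C$-module. Koszulness is preserved by field extensions, by tensor products over $K$, and by factoring out a regular linear form \cite{Conca,PP}. We need two further facts.

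\begin{thm}[Avramov--Eisenbud \cite{AE}]\label{AE}
If $A$ is Koszul, then every finitely generated graded $A$-module that is linear over $R$ is linear over $A$.
\end{thm}

\begin{thm}[Gulliksen \cite{Gulliksen}, Herzog \cite{Herzog1}]\label{trivial}
Let $B$ be a finitely generated linear module over a Koszul algebra $C$, and let $T=C\ltimes B(-1)$ be the trivial extension. Then every linear $C$-module is linear over $T$. In particular, $T$ is Koszul.
\end{thm}

The second statement is read off from the graded form of the identity $P^T_M(t)=P^C_M(t)/(1-tP^C_B(t))$ between Poincar\'e series.

\subsection{The Lie algebra of a Koszul algebra}\label{Lie}

We recall the standard description of the minimal model of $A$; see \cite{PP}, \cite{FL} and \cite[Section 10]{Avramov}. Let $V=R_1^*$, so that elements of $R$ are functions on $V$. The quadratic dual $U=A^!$ is the enveloping algebra of a graded Lie superalgebra $L=\bigoplus_{j\geq1}L_j$, in which $L_j$ has the parity of $j$. One has $L_1=V$ and $L_2=I_2^*$. The bracket on $L_1$ is given by polarization:
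\begin{equation}\label{polar}
\langle[u,v],f\rangle=f(u+v)-f(u)-f(v)\qquad (u,v\in V,\ f\in I_2).
\end{equation}
Thus $\ad u\colon L_1\to L_2$ is the Jacobian matrix of $I$ evaluated at $u$.

Let $\mathfrak g\subseteq L$ be a graded subalgebra. Its Chevalley--Eilenberg algebra $\cC(\mathfrak g)$ is the free graded-commutative algebra on the spaces $\mathfrak g_{j+1}^*$ for $j\geq0$, placed in homological degree $j$ and internal degree $j+1$. The differential is dual to the bracket. It is characterized by the equation $\partial\omega+\omega^2=0$, where $\omega\in\prod_j\mathfrak g_j^*\otimes\mathfrak g_j$ is the tautological element. Products are taken in $\prod_j\cC(\mathfrak g)\otimes U_j$ with the usual sign rule.

Consequently, if $\cD$ is a graded-commutative DG algebra, then DG algebra maps $\cC(\mathfrak g)\to\cD$ correspond to solutions of
\begin{equation}\label{MC}
\partial\alpha+\alpha^2=0,\qquad \alpha\in\prod_{j\geq0}\cD_j\otimes\mathfrak g_{j+1}.
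\end{equation}
The map attached to $\alpha$ takes $\omega$ to $\alpha$.

Note that $\cC(L)_0=R$ and $H_0(\cC(L))=A$. The full homology of $\cC(L)$ is $\Ext_U(K,K)$. Koszul duality therefore takes the following form.

\begin{thm}[{\cite[Chapter 2]{PP}, \cite{FL}}]\label{model}
If $A$ is Koszul, then the augmentation $\cC(L)\to A$ is a quasi-isomorphism.
\end{thm}

\subsection{Pure diagrams}

Let $d=(d_0<\cdots<d_\delta)$ be a sequence of integers. The {\em pure diagram} $\pi(d)$ is the table with entry $\prod_{j\neq i}|d_j-d_i|^{-1}$ in position $(i,d_i)$ and zeros elsewhere.

\begin{thm}[Eisenbud--Schreyer \cite{ES}]\label{BS}
The table $(\beta_{i,j}(M))$ of a graded module $M$ of finite length over a polynomial ring in $\delta$ variables is a nonnegative linear combination of pure diagrams $\pi(d_0,\ldots,d_\delta)$.
\end{thm}

\section{Main results}

\subsection{The method of proof}

After factoring out regular linear forms we may assume that $A$ has depth zero, so that $\pd(A)=N$. We must then bound $\delta=N-\ell$, the dimension of the kernel of the Jacobian matrix at a general point. We take coordinates $x_1,\ldots,x_\delta$ along this kernel and estimate the Koszul homology $H(\underline x;A)$ in two ways. The first estimate says that each of its rows has size polynomial in $\ell$ and $\delta$. This is where the Koszul property is used.

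\begin{prop}\label{upper}
Let $A$ be Koszul. Then $r\leq\ell$. Furthermore, there is a basis $x_1,\ldots,x_\delta,y_1,\ldots,y_\ell$ of $R_1$ such that, for all $i$ and $q$, the number
$b_{i,q}=\dim_K H_i(\underline x;A)_{i+q}$ is at most the coefficient of $s^it^q$ in
\[
\prod_{j\geq0}(1-s^jt)^{-\ell}.
\]
\end{prop}

The second estimate says that a long resolution with few rows has exponential size.

\begin{prop}\label{lower}
Let $M$ be a graded module of finite length over $K[x_1,\ldots,x_\delta]$ that vanishes in negative degrees, and let $q\geq0$.
\begin{enumerate}
\item If $M$ has a nonzero socle element of degree at most $q$, then
\[
2^\delta\leq\binom{\delta+q}{q}\sum_{i\leq\delta}\ \sum_{k\leq q}\beta_{i,i+k}(M).
\]
\item Suppose that $\beta_{j,j+q}(M)\neq0$ and that $\sum_{i\leq j}\beta_{i,i+k}(M)\leq D$ for every $k\leq q$. Then $j\leq q+(q+1)\log_2D$.
\end{enumerate}
\end{prop}

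We prove Proposition~\ref{upper} in Section 4 and Proposition~\ref{lower} in Section 5.

\subsection{Proof of the main theorem}

\begin{thm}\label{main}
Let $A$ be Koszul and set $\Delta=2r\log_2(128\ell/r)$. Then $\pd(A)\leq\ell+\Delta$ and $\sum_i\beta_i(A)\leq2^{\ell+\Delta}$.
\end{thm}

\begin{proof}
Factoring out a maximal $A$-regular sequence of linear forms preserves the Koszul property and the Betti table. It replaces $K[I_2]$ by a quotient, so it does not increase $\ell$. Since $\ell+\Delta$ increases with $\ell$, we may assume that $\depth A=0$. In the notation of Proposition~\ref{upper} we then have $\pd(A)=\ell+\delta$. Set
\[
b=\sum_{i\leq\delta}\ \sum_{q\leq r}b_{i,q},\qquad \rho=\ell/r\geq1 .
\]

We first bound $b$ from above. Let $s=2^{-1/4}$, $c=(1-s)^{-1}<6.29$ and $t=(1+c\rho)^{-1}$. Since $-\ln(1-s^jt)\leq s^jt/(1-t)=s^j/(c\rho)$, we have
\[
\prod_{j\geq0}(1-s^jt)^{-\ell}\leq \exp(\ell/\rho)=e^r.
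\]
For $i\leq\delta$ and $q\leq r$ we have $s^it^q\geq s^\delta t^r$. Proposition~\ref{upper} therefore gives
\begin{equation}\label{bbound}
b\leq s^{-\delta}t^{-r}e^r=2^{\delta/4}\bigl(e(1+c\rho)\bigr)^r\leq2^{\delta/4}(20\rho)^r.
\end{equation}
In the same way,
\[
\binom{\delta+r}{r}=\sum_{i\leq\delta}\binom{i+r-1}{i}\leq s^{-\delta}(1-s)^{-r}=2^{\delta/4}c^r .
\]

Next we bound $b$ from below. The algebra $A$ has a nonzero homogeneous socle element. Its degree $k$ satisfies $\beta_{N,N+k}(A)\neq0$, so $k\leq r$. View $M=A/A_{\geq r+2}$ as a module of finite length over $K[\underline x]$. By Remark~\ref{rows}, its Betti numbers in the rows $q\leq r$ are the $b_{i,q}$. Proposition~\ref{lower}(1) now yields
\[
2^\delta\leq\binom{\delta+r}{r}\,b\leq2^{\delta/2}(20c\rho)^r\leq2^{\delta/2}(128\rho)^r .
\]
This says that $\delta\leq\Delta$, which is the first assertion.

Finally, \eqref{bbound} gives $b\leq2^{\Delta/4}2^{\Delta/2}\leq 2^\Delta$. By Remark~\ref{rows}, $\sum_i\beta_i(A)\leq2^\ell b\leq2^{\ell+\Delta}$.
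\end{proof}

\begin{cor}\label{asymptotic}
Let $A$ be a Koszul algebra defined by $n$ quadrics.
\begin{enumerate}
\item If $r\leq\varepsilon n$ with $0<\varepsilon\leq1$, then $\pd(A)$ and $\log_2\sum_i\beta_i(A)$ are at most $\bigl(1+2\varepsilon\log_2(128/\varepsilon)\bigr)n$.
\item If $n\geq\ell+\Delta$, then $\pd(A)\leq n$ and $\sum_i\beta_i(A)\leq2^n$.
\item In all cases $\pd(A)\leq15\ell$.
\end{enumerate}
\end{cor}

\begin{proof}
We have $r\leq\ell\leq n$. In the region $0<r\leq\ell$, the function $\Delta$ is increasing in both $r$ and $\ell$. All three statements thus follow from Theorem~\ref{main}.
\end{proof}

The factor in (1) tends to $1$ as $\varepsilon\to0$. This is best possible, since the monomial ideal $z_0(z_1,\ldots,z_n)$ defines a Koszul algebra of regularity $1$, projective dimension $n$ and total Betti number $2^n$.

The next example shows that an error term growing with $r$ is necessary in Theorem~\ref{main}. It completes the proof of the theorem in the introduction; for $r=1$ one can take $K[z]/(z^2)$. The construction uses the spinor module on a three-dimensional quadric, for which we refer to \cite{BEH}.

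\begin{eg}\label{tight}
For every $m\geq1$ there is a Koszul algebra of depth zero in $N=9m+4^m$ variables with $r=m+1$ and $\ell=N-m$. Its projective dimension is $\ell+r-1$.
\end{eg}

\begin{proof}
The construction is defined over $\mathbb Q$, so we may assume that $K$ is algebraically closed. Let $Q=x_1^2+x_2x_3-x_4x_5$, let $C=K[x_1,\ldots,x_5]/(Q)$, and let
\[
\gamma(x)=\begin{pmatrix}
x_1&x_2&0&x_5\\
x_3&-x_1&-x_5&0\\
0&x_4&x_1&x_3\\
-x_4&0&x_2&-x_1
\end{pmatrix},\qquad\text{so that}\qquad\gamma(x)^2=Q\cdot\mathrm{Id}.
\]
Let $B$ be the $C$-module with generators $y=(y_1,\ldots,y_4)^T$ of degree zero and relations $\gamma(x)y=0$. Every differential in its minimal resolution over $C$ is $\gamma(x)^T$, so $B$ is linear. By Theorem~\ref{trivial}, the algebra
\[
T=C\ltimes B(-1)=K[x_1,\ldots,x_5,y_1,\ldots,y_4]\big/\bigl((Q)+(\gamma(x)y)+(y_1,\ldots,y_4)^2\bigr)
\]
is Koszul. Let $\tau\colon B^4\to K$ send the generator $y_i$ of the $j$th summand to $1$ if $i=j$ and to $0$ otherwise. Set $Z=\ker\tau$.

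We claim that $Z$ is linear over $C$. By the long exact sequence of $\Tor$, it is enough to show that $\Tor^C(\tau,K)$ is surjective. Equivalently, we show that the map
\[
\Ext_C(K,K)\longrightarrow\Ext_C(B,K)^4,\qquad u\longmapsto u\tau,
\]
is injective. The algebra $\Ext_C(K,K)$ is generated by the vectors $v\in K^5$, in degree one, and a central element $t$ of degree two, subject to $v^2=Q(v)t$. Choose an orthonormal basis $v_1,\ldots,v_5$ for $Q$. Then $\Ext^i_C(K,K)$ has a basis consisting of the elements $t^kv_{j_1}\cdots v_{j_p}$ with $j_1<\cdots<j_p$ and $2k+p=i$.

Each $\Ext^i_C(B,K)$ is a copy of $K^4$, and $v$ acts as $\gamma(v)$ up to a sign depending only on $i$. Hence the basis element above takes $\tau$ to the four columns of $\pm\gamma(v_{j_1})\cdots\gamma(v_{j_p})$. The $16$ such products with $p$ even are linearly independent, because the even Clifford algebra of a nondegenerate form of rank five is simple. Multiplying by $\gamma(v_1)$ shows the same for $p$ odd. This proves the claim.

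By Theorem~\ref{trivial}, $Z$ is linear over $T$ as well. Hence $M=T^4/Z(-1)$ is a linear $T$-module. Its minimal relations have coefficients in the span of the $y_i$, and there is an exact sequence
\begin{equation}\label{Mseq}
0\longrightarrow K(-1)\longrightarrow M\longrightarrow C^4\longrightarrow0 .
\end{equation}
Taking tensor products over $K$, we find that $M^{\otimes m}$ is linear over the Koszul algebra $T^{\otimes m}$. Therefore
\[
A=T^{\otimes m}\ltimes M^{\otimes m}(-1)
\]
is a Koszul algebra in $9m+4^m$ variables.

By \eqref{Mseq}, $A$ has a nonzero socle element of degree $m+1$. So $\depth A=0$ and $r\geq m+1$. The modules $C$, $B(-1)$ and $K(-1)$ have regularity one over the polynomial ring. Thus $T$ and $M$ have regularity at most one, and $r\leq m+1$.

It remains to compute $\ell$. The equations of $A$ are the $m$ copies of $Q$ and $\gamma(x)y$, together with quadrics that involve none of the $5m$ variables $x$. The latter include the squares of all the other variables. So at a general point, the kernel of the Jacobian matrix is a direct sum of $m$ spaces of the form
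\[
\{w\in K^5:\ \gamma(w)y=0,\ \ \partial_wQ(x)=0\}.
\]
The map $w\mapsto\gamma(w)y$ has rank at most three, since $(-y_3,-y_4,y_1,y_2)\,\gamma(w)y=0$. It has rank three at $y=(1,0,0,0)^T$. For general $x$ the equation $\partial_wQ(x)=0$ imposes one more condition. Each of the $m$ spaces is therefore a line, and $\ell=N-m$.
\end{proof}

For $m=1$ this is an algebra with $40$ quadrics in $13$ variables, of analytic spread $12$ and projective dimension $13$. These algebras have $n>N$, so they do not contradict the bound $\pd(A)\leq n$.

\subsection{A more detailed analysis}

The error term in Theorem~\ref{main} involves the total number of rows in the Betti table. A fixed row obeys a bound that does not depend on this number.

\begin{thm}\label{rowthm}
Let $A$ be Koszul and let $q\geq1$. If $\beta_{p,p+q}(A)\neq0$, then
\[
p\leq\ell+5q^2\log_2(4\ell).
\]
\end{thm}

\begin{proof}
Take the basis of Proposition~\ref{upper}. By Remark~\ref{rows}, $b_{j,q}\neq0$ for some $j$ with $p-\ell\leq j\leq p$. Corollary~\ref{asymptotic} gives $j\leq15\ell$. For $k\leq q$, Proposition~\ref{upper} bounds $\sum_{i\leq j}b_{i,k}$ by the number of monomials of degree $k$ in $\ell(j+1)$ variables. This number is at most $(4\ell)^{2q}$. Now apply Proposition~\ref{lower}(2) to the $K[\underline x]$-module $A/A_{\geq q+2}$. We obtain
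\[
p-\ell\leq j\leq q+2q(q+1)\log_2(4\ell)\leq5q^2\log_2(4\ell).\qedhere
\]
\end{proof}

\begin{rmk}
Theorems~\ref{main} and \ref{rowthm} both fail without the Koszul hypothesis. Consider McCullough's ideals $(x^2,y^2,a_1x+b_1y,\ldots,a_{n-2}x+b_{n-2}y)$ from \cite{McCullough}, which show that the bound of \cite{HMMS} is attained. Over $K[\underline a,\underline b]$, the quotient ring is the direct sum of $K[\underline a,\underline b]$, the cokernel of a generic $2\times(n-2)$ matrix generated in degree one, and $K(-2)$. The Buchsbaum--Rim complex shows that it has regularity two. Yet its projective dimension is $2n-2\geq2\ell-2$.
\end{rmk}

\section{Koszul homology along the kernel of the Jacobian matrix}

In this section we prove Proposition~\ref{upper}, using the notation of Subsection~\ref{Lie}. The spaces $L_j$ usually grow exponentially with $j$. We first show that the part of $L_j$ reached by bracketing with the kernel of the Jacobian matrix stays bounded. The case $j=1$ of the following lemma is a classical observation of Flanders \cite{Flanders} on spaces of matrices of bounded rank.

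\begin{lem}\label{stationary}
Choose $u\in V$ such that $\ad u\colon L_1\to L_2$ has the maximal rank $\ell$, and let $W\subseteq V$ be its kernel. For $j\geq1$, let $(\ad W)^jV\subseteq L_{j+1}$ be the span of the brackets $[w_1,[w_2,\ldots,[w_j,v]\ldots]]$ with $w_i\in W$ and $v\in V$. Then
\[
(\ad W)^jV\subseteq(\ad u)^jV.
\]
In particular, $\dim_K(\ad W)^jV\leq\ell$.
\end{lem}

\begin{proof}
Let $w\in W$ and $v\in V$. Choose $v_1,\ldots,v_\ell$ such that the $[u,v_i]$ form a basis of $[u,V]$. Suppose that $[v,w]\notin[u,V]$. Then, for all but finitely many $\lambda\in K$, the $\ell+1$ vectors
\[
[u+\lambda v,v_1],\ \ldots,\ [u+\lambda v,v_\ell],\quad [u+\lambda v,w]=\lambda[v,w]
\]
are linearly independent. This contradicts the maximality of $\ell$ and proves the case $j=1$.

Since $[u,w]=0$, the operators $\ad u$ and $\ad w$ anticommute on $L$. Hence
\[
[w,(\ad u)^jv]=\pm(\ad u)^j[w,v]\in(\ad u)^{j+1}V,
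\]
and the inclusion follows by induction. Finally, $(\ad u)^jV$ is an image of the $\ell$-dimensional space $[u,V]$.
\end{proof}

Next we write down Koszul cycles in terms of such brackets. Minimal models were used to study the Koszul homology of $A$ in \cite{FL} and \cite{ACI}. We need the comparison with the Koszul complex in explicit form, and we obtain it from the usual gauge action on solutions of \eqref{MC}.

Let $W\subseteq V$ be any subspace. Choose a basis $w_1,\ldots,w_\delta$ of $W$ and a basis $v_1,\ldots,v_{N-\delta}$ of a complement $V'$. Let $x_1,\ldots,x_\delta,y_1,\ldots,y_{N-\delta}$ be the dual basis of $R_1$, and let $A\otimes\Lambda$ be the Koszul complex on $\underline x$. In the Lie superalgebra $(A\otimes\Lambda)\otimes L$ consider the elements
\[
\theta=\sum_a\xi_a\otimes w_a,\qquad \chi=\sum_ax_a\otimes w_a+\sum_by_b\otimes v_b .
\]
Here $\theta$ is even, $\chi$ is odd, and $\partial\theta=\sum_ax_a\otimes w_a$. For $j\geq0$ set
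\begin{equation}\label{alpha}
\alpha_j=\frac1{j!}(\ad\theta)^j\Bigl(\chi-\frac{\partial\theta}{j+1}\Bigr)\ \in\ (A_1\otimes\Lambda^j)\otimes L_{j+1}.
\end{equation}
Let $\cV_j\subseteq A_1\otimes\Lambda^j$ be the span of the coefficients of $\alpha_j$ with respect to a basis of $L_{j+1}$.

\begin{lem}\label{cycles}
If $A$ is Koszul, then every class in $H_i(\underline x;A)_{i+q}$ is represented by a cycle in
\[
\sum_{j_1+\cdots+j_q=i}\cV_{j_1}\cdots\cV_{j_q}.
\]
\end{lem}

\begin{proof}
Let $L'=V'\oplus L_{\geq2}$. This is a subalgebra of $L$, and $\cC(L')=\cC(L)/(\underline x)$. Let $\cD=\cC(L)\otimes\Lambda$ be the Koszul complex on $\underline x$ over $\cC(L)$. There are maps of DG algebras
\[
\cC(L')\xleftarrow{\ \pi\ }\cD\xrightarrow{\ \epsilon\ }A\otimes\Lambda ,
\]
where $\pi$ kills the $x_a$ and the $\xi_a$. The map $\pi$ is a quasi-isomorphism because $\cC(L)$ is a nonnegative complex of free $K[\underline x]$-modules. The map $\epsilon$ is a quasi-isomorphism by Theorem~\ref{model}.

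We construct a section of $\pi$. Let $\omega$ be the tautological element of $L$, and regard $\omega$ and $\theta$ as elements of the DG algebra $\prod_j\cD\otimes U_j$. The element $\theta$ is even and nilpotent, so we may form
\[
\widetilde\alpha=e^{\theta}\omega e^{-\theta}-\partial(e^{\theta})e^{-\theta}
=\sum_{j\geq0}\frac{(\ad\theta)^j\omega}{j!}-\sum_{j\geq0}\frac{(\ad\theta)^j\partial\theta}{(j+1)!}.
\]
The first expression gives
\[
\partial\widetilde\alpha+\widetilde\alpha^2=e^\theta(\partial\omega+\omega^2)e^{-\theta}=0.
\]
The second shows that $\widetilde\alpha$ lies in $\prod_j\cD_j\otimes L_{j+1}$ and that its component in $\cD_0\otimes L_1$ is $\sum_by_b\otimes v_b$. Thus $\widetilde\alpha$ solves \eqref{MC} for $\mathfrak g=L'$. It therefore defines a map of DG algebras $\psi\colon\cC(L')\to\cD$, which preserves internal degrees.

Since $\pi(\theta)=0$, the element $\pi(\widetilde\alpha)=\pi(\omega)$ is the tautological element of $L'$. Hence $\pi\psi$ is the identity, and $\epsilon\psi\colon\cC(L')\to A\otimes\Lambda$ is a quasi-isomorphism. Since $\epsilon(\omega)=\chi$, we have $\epsilon(\widetilde\alpha)=\sum_j\alpha_j$. So $\epsilon\psi$ takes the generators of homological degree $j$ into $\cV_j$. A monomial in the generators that has homological degree $i$ and internal degree $i+q$ has exactly $q$ factors. The lemma follows.
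\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
First apply Lemma~\ref{cycles} with $W=V$. In this case $\partial\theta=\chi$, so $\alpha_0=0$, and for $j\geq1$ the element $\alpha_j$ is a scalar multiple of $(\ad\theta)^{j-1}[\theta,\chi]$. By \eqref{polar}, the coefficients of $[\theta,\chi]$ are elements $df=\sum_a(\partial f/\partial x_a)\xi_a$ with $f\in I_2$. Hence every $\cV_j$ lies in the ideal of $A\otimes\Lambda$ generated by these elements. Any product of $\ell+1$ of them is zero, because the minors of size $\ell+1$ of the Jacobian matrix vanish. Thus $\beta_{i,i+q}(A)=0$ for $q>\ell$, that is, $r\leq\ell$.

Now take for $W$ the kernel in Lemma~\ref{stationary}, so that $\delta=N-\ell$. Then $\cV_0$ is spanned by $y_1,\ldots,y_\ell$. For $j\geq1$, formula \eqref{alpha} shows that
\[
\alpha_j\in(A_1\otimes\Lambda^j)\otimes(\ad W)^jV,
\]
so $\dim_K\cV_j\leq\ell$ by Lemma~\ref{stationary}. The algebra $A\otimes\Lambda$ is graded-commutative. Hence the space in Lemma~\ref{cycles} is spanned by unordered products of $q$ basis vectors of the $\cV_j$, of total homological degree $i$. The number of these products is at most the coefficient of $s^it^q$ in $\prod_{j\geq0}(1-s^jt)^{-\ell}$.
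\end{proof}

\section{Long resolutions with few rows}

This section contains the proof of Proposition~\ref{lower}, which does not involve Koszul algebras. Let $S=K[x_1,\ldots,x_\delta]$. For the first part we compare the sum of the entries of a pure diagram with its last entry. Similar estimates, normalized by the first entry, appear in work of Erman \cite{Erman}.

\begin{proof}[Proof of Proposition~\ref{lower}(1)]
Let $k\leq q$ be the degree of a nonzero socle element and set $m=\delta+k$. Then $\beta_{\delta,m}(M)\geq1$. Decompose the Betti table of $M$ as in Theorem~\ref{BS}, and consider a diagram $\pi(d)$ that occurs and has $d_\delta=m$. We have $d_0\geq0$ and $d_i\leq i+k$, so all the nonzero entries of $\pi(d)$ lie in rows $0,\ldots,k$. Since $\binom mk\leq\binom{\delta+q}{q}$, it suffices to show that the sum of the entries of $\pi(d)$ is at least $2^\delta/\binom mk$ times its last entry.

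The set $\{0,\ldots,m\}\setminus\{d_0,\ldots,d_\delta\}$ has $k$ elements. Let $P$ be the monic polynomial of degree $k$ having them as its roots. The entry of $\pi(d)$ in column $i$ equals $\binom m{d_i}|P(d_i)|/m!$. So the ratio in question is
\[
\frac1{P(m)}\sum_{a=0}^m\binom ma|P(a)|.
\]
The roots of $P$ are distinct integers in $[0,m-1]$, which gives $0<P(m)\leq k!\binom mk$. The $k$th difference of $P$ is the constant $k!$. Vandermonde's identity and the triangle inequality therefore yield
\[
\sum_{a=0}^m\binom ma|P(a)|=\sum_{i=0}^\delta\binom\delta i\sum_{j=0}^k\binom kj|P(i+j)|\geq2^\delta k! .
\]
The ratio is thus at least $2^\delta/\binom mk$.
\end{proof}

For the second part we use Herzog's construction of Koszul cycles from the derivatives of the maps in a free resolution \cite{Herzog2}. We recall it in the course of the proof.

\begin{proof}[Proof of Proposition~\ref{lower}(2)]
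We may assume that $j>q$. Write the minimal free resolution of $M$ as $(S\otimes E,\varphi)$, where $E=\bigoplus_iE_i$ is a bigraded vector space. Let $\varphi^{(m)}$ be the part of $\varphi$ whose entries have degree $m\geq1$.

Identify the Koszul complex $\Omega=S\otimes\Lambda$ with the algebra of polynomial differential forms, and let $d$ be the exterior derivative. On forms of internal degree $m>0$ put $h=d/m$. Euler's formula gives $\partial h+h\partial=1$ in positive degrees.

Choose a nonzero $z_0\in E_j$ of degree $j+q$. Define $z_i\in\Omega^i\otimes E_{j-i}$ recursively by $z_{i+1}=h\varphi z_i$. By induction $\partial z_{i+1}=\varphi z_i$. Hence the image of $z_j$ in $M\otimes\Lambda^j$ represents, up to sign, the class of $z_0$ under the isomorphism $\Tor_j^S(M,K)\cong H_j(\underline x;M)$. In particular $z_j\neq0$.

Since $dz_i=0$, we have $d(\varphi z_i)=d\varphi\wedge z_i$. Thus $z_j$ is a linear combination of the terms
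\[
d\varphi^{(m_j)}\wedge\cdots\wedge d\varphi^{(m_1)}z_0,
\]
and one of them is nonzero. As $E_0$ lies in nonnegative degrees, this term has $m_1+\cdots+m_j\leq j+q$. So at most $q$ of the $m_i$ exceed $1$. Consequently some $p$ consecutive $m_i$ are equal to $1$, where $p\geq(j-q)/(q+1)$.

Write $\varphi^{(1)}=\sum_ax_a\varphi_a$. The operators $\varphi_a$ on $E$ preserve rows. They anticommute and have square zero, because $(\varphi^{(1)})^2=0$. The nonzero term above provides a vector $v$, lying in a row $k\leq q$ and a column at most $j$, such that $\varphi_{a_1}\cdots\varphi_{a_p}v\neq0$ for some indices $a_1,\ldots,a_p$. Every nonzero ideal of an exterior algebra contains its top degree. Hence $v$ generates a free module over the exterior algebra on $p$ generators, acting through $\varphi_{a_1},\ldots,\varphi_{a_p}$. This module lies in row $k$ and in columns at most $j$. Therefore $2^p\leq D$, and the assertion follows.
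\end{proof}

\section{Koszul algebras whose ideal lies in a linear prime}

In this section $K$ is an arbitrary field. The hardest case in \cite{HMMS} is that of an ideal contained in a prime generated by linear forms. If that prime has height $b$, then the projective dimension can be as large as $b(n-b+1)$ \cite{McCullough}. For Koszul algebras we prove a much smaller bound, which is the one in Question~\ref{QACI} when $b\leq3$.

Let $R=K[x_1,\ldots,x_a,y_1,\ldots,y_b]$, suppose that $I\subseteq(y_1,\ldots,y_b)$, and set $P=(y_1,\ldots,y_b)A$. The following lemma was suggested by Blum's theorem that the strands of a bigraded Koszul algebra have linear resolutions \cite{Blum}.

\begin{lem}\label{lift}
If $A$ is Koszul, then every socle element of $A$ of degree $s$ is the image of an element of degree $s$ in the socle of $\Sym^s_A(P)$.
\end{lem}

\begin{proof}
The module $A/P=K[\underline x]$ is linear over $R$, hence over $A$ by Theorem~\ref{AE}. So in the minimal $A$-free resolution $F$ of $P$, the module $F_j$ is generated in degree $j+1$. Let $G^i=F^{\otimes i}$, with tensor products over $A$ and $G^0=A$. Then $G^i_j$ is generated in degree $i+j$. The composite $F\to P\subseteq A$ induces maps $G^{i+1}\to G^i$. The cone of this map is quasi-isomorphic to $A/P\otimes G^i$.

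Let $\cK$ be the Koszul complex over $A$ on all $N$ variables. The homology $H_k(\cK\otimes A/P)$ is concentrated in degree $k$. Filtering by the homological degree in $G^i$, we see that $H_N(\cK\otimes A/P\otimes G^i)$ is concentrated in degree $N+i$. Applying this for $i=0,\ldots,s-1$ shows that
\[
H_N(\cK\otimes G^s)_{N+s}\longrightarrow H_N(\cK)_{N+s}
\]
is surjective. This map factors through $H_N(\cK\otimes\Sym^s_A(P))_{N+s}$. For any module $M$, the space $H_N(\cK\otimes M)_{N+s}$ is the degree $s$ part of the socle of $M$. The lemma follows.
\end{proof}

\begin{thm}\label{linearprime}
Let $A=R/I$ be a Koszul algebra defined by $n$ quadrics, over any field. If $I$ is contained in an ideal generated by $b$ linear forms, then
\[
\pd(A)\leq n+\max\{0,b-3\}.
\]
\end{thm}

\begin{proof}
Extend the field and factor out a maximal regular sequence of linear forms. This does not increase $b$. We may therefore assume that $\depth A=0$ and use the notation above, with $\pd(A)=a+b$ and $b\geq1$. We must show that $n-a\geq\min\{b,3\}$.

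Write the generators of $I$ as $f_k=\sum_jc_{kj}(x,y)y_j$ with linear forms $c_{kj}$. Then
\[
\Sym_A(P)=A[t_1,\ldots,t_b]\Big/\Bigl(y_it_j-y_jt_i,\ \ \sum_jc_{kj}t_j\Bigr).
\]
By Lemma~\ref{lift} there is a form $g\in K[\underline t]$ such that $g(y)\notin I$ and such that $g(t)$ is annihilated by $R_1$ in $\Sym_A(P)$. As $I$ contains no linear forms, each $z\in R_1$ satisfies an identity
\begin{equation}\label{socle}
z\,g(t)=\sum_{k,j}h_k(t)\,c_{kj}(x,y)\,t_j+\sum_{i<j}h_{ij}(t)(y_it_j-y_jt_i)
\end{equation}
in $R[\underline t]$, with forms $h_k,h_{ij}\in K[\underline t]$ that depend on $z$.

Let $S=K[\underline y]$ and consider the map
\[
\Phi\colon S^n\longrightarrow\bigoplus_{i=1}^aSx_i,\qquad (h_k)\longmapsto\sum_{k,j}h_k\,c_{kj}(x,0)\,y_j .
\]
In \eqref{socle} take $z=x_i$, set $y=0$, and then rename $t$ as $y$. This shows that $g(y)x_i$ lies in the image of $\Phi$. Hence $\Phi$ has rank $a$, and $Z=\ker\Phi$ is a reflexive module of rank $n-a$.

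For $(h_k)\in Z$ we have $\sum_kh_kf_k=\sum_kh_kf_k(0,y)\in S$. These sums form a homogeneous ideal $J\subseteq I\cap S$, and $J$ is a quotient of $Z$. Now take $z=y_i$ in \eqref{socle}. Comparing the terms that involve $\underline x$ shows that $(h_k(y))\in Z$. Setting $t=y$ then gives $y_ig(y)\in J$. Since $g(y)\notin J$, we conclude that $J\neq0$ and $\depth S/J=0$.

Suppose that $n-a<\min\{b,3\}$. Since $J\neq0$, we have $n-a\in\{1,2\}$. Thus $b\geq2$ and $\depth Z\geq2$. The kernel of $Z\to J$ is reflexive of rank $n-a-1$. It is zero if $n-a=1$. If $n-a=2$, it is free of rank one and has depth $b\geq3$. In both cases $\depth J\geq2$, so $\depth S/J\geq1$. This is a contradiction.
\end{proof}

\section{Final questions}

Theorem~\ref{main} and Example~\ref{tight} determine the largest possible value of $\pd(A)-\ell$ up to a logarithmic factor. It is natural to ask whether this factor is needed.

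\begin{qst}\label{qst1}
Is there a constant $c$ such that $\pd(A)\leq\ell+cr$ for every Koszul algebra $A$ in characteristic zero? Does the bound $\ell+r-1$ of Example~\ref{tight} always hold?
\end{qst}

The logarithm enters our proof because we compare $2^\delta$ with a number of monomials that depends on $\ell$. Removing it would require more information about the spaces $(\ad W)^jV$ than their dimensions. Even a positive answer would not by itself settle Question~\ref{QACI}. One would still have to show that any excess of $\pd(A)$ over $\ell$ is matched by an equal excess of $n$ over $\ell$.

Characteristic zero is used to identify $\ell$ with the Jacobian rank, in formula \eqref{alpha}, and in the proof of Proposition~\ref{lower}(2). Theorem~\ref{linearprime}, on the other hand, holds over every field.

\begin{qst}\label{qst2}
Do Theorems~\ref{main} and \ref{rowthm} hold in positive characteristic?
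\end{qst}

\end{document}
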